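\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathrm{R}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
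\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Finite flat covers and $p$-divisibility of coherent cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the higher cohomology of the structure sheaf of a projective scheme over a noetherian ring becomes divisible by a prime $p$ on a finite \emph{flat} cover, and that its $p$-power torsion dies there. This strengthens theorems of Bhatt, in which the cover is an alteration or a finite surjection. Along the way, we show that finite flat covers kill higher \'etale cohomology with finite constant coefficients on projective schemes over $\Z_{(p)}$-algebras.
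\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime, let $X$ be a proper scheme over a noetherian ring, and let $\alpha \in H^i(X,\cO_X)$ with $i>0$. How mild can a proper surjection $\pi:Y \to X$ be if $\pi^*\alpha$ is to be divisible by $p$? Bhatt proved in \cite[Theorem 1.1]{Bpdiv} that one can take $\pi$ to be an alteration. The strongest result known to us is \cite[Theorem 3.1]{BCM}, from his work with Lurie: one can take $\pi$ to be finite, and kill $p$-torsion classes as well. One cannot take $\pi$ to be \'etale, as a K3 surface over $\overline{\F}_p$ shows. We prove that, for projective $X$, one can take $\pi$ to be finite and {\em flat}.

\begin{theorem}
\label{main}
Let $f:X \to S$ be a projective morphism of noetherian schemes with $S$ affine. Then there is a finite flat surjective morphism $\pi:Y \to X$ such that, for all $i>0$,
\[ \pi^*\big(H^i(X,\cO_X)\big) \subset p\,H^i(Y,\cO_Y) \qquad\text{and}\qquad \pi^*\big(H^i(X,\cO_X)[p^\infty]\big) = 0. \]
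\end{theorem}

There is no assumption on the singularities of $X$, on the dimension of $S$, or on the flatness of $f$. Theorem \ref{main} implies both results quoted above, for all proper morphisms (Corollary \ref{propercor}), and its proof uses neither of them. In characteristic $p$, the statement for finite covers goes back to \cite{HH} and \cite{Bsplinter}.

The covers in \cite{BCM} are extracted from an absolute integral closure, which gives no control over their local structure. By contrast, our $Y$ is Cohen--Macaulay whenever $X$ is, and flat over $S$ whenever $X$ is. Flatness cannot be gained by refining an arbitrary finite cover. For example, a normal integral finite cover of a smooth variety in characteristic $0$ that is not Cohen--Macaulay is dominated by no finite flat cover, because of the trace map. The price we pay is that $Y$ is usually neither reduced nor irreducible. We do not know if $Y$ can be chosen integral when $X$ is so.

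One step of the proof gives the following \'etale analogue. It applies in particular over every field.

\begin{theorem}
\label{etale}
Let $X$ be a projective scheme over a noetherian $\Z_{(p)}$-algebra, and let $M$ be a finite abelian group. Then every class in $H^i_\et(X,M)$ with $i>0$ is killed by a finite flat surjective morphism $Y \to X$.
\end{theorem}

Without flatness, this is due to Bhatt \cite[Theorem 1.1]{Bann}. The affine case is known \cite[Tag 0GY6]{Stacks}, and there is a version for Stein spaces \cite{Benoist}. The case $i=2$ is closely related to Gabber's theorem on the Brauer group \cite{dJ}; see \cite{KV} and the recent preprint \cite{Azu}.

\subsection*{Outline of the proof of Theorem \ref{main}}
We pass to the limit $X_\infty$ of all finite flat covers of $X$, and treat its reduced subscheme and its nilradical separately. The reduced subscheme has perfectoid $p$-adic completion, so its coherent cohomology modulo $p$ is governed by \'etale cohomology. To kill the latter, we map $X$ to $\P^1$ and argue by induction with the Mayer--Vietoris sequence. This requires extending finite flat covers across a fibre of $X \to \P^1$. Vector bundles need not extend across a fibre, but an identity between representations of $\GL_n$ shows that they do so after tensoring with another bundle, and this is enough. For the nilradical, we must trivialise certain torsors under vector bundles. In characteristic $p$ one would use a Frobenius neighbourhood of a section, but these neighbourhoods do not lift $\GL_n$-equivariantly to characteristic $0$. After tensoring with the Steinberg representation, they do lift as modules. A homological argument then turns these modules into algebras.

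\subsection*{Organisation of this paper}
Both theorems are proven in \S\ref{sec:main}. We extend covers in \S\ref{ss:extend}, deduce Theorem \ref{etale} in \S\ref{ss:etale}, treat nilpotent classes in \S\ref{ss:nil}, and finish the proof in \S\ref{ss:perfd}. Proper morphisms that are not projective are discussed in \S\ref{sec:proper}.

\subsection*{Acknowledgements}
The strategy of passing from \'etale to coherent cohomology through perfectoid rings is that of Bhatt and Lurie \cite{BCM}. Gluing over two open sets after modifying vector bundles is modelled on Gabber's work \cite{Gabber}. Other borrowed ideas are credited where they are used.

\section{The main theorem}
\label{sec:main}

A {\em flat cover} is a finite locally free surjective morphism. Flat covers are stable under composition and base change. A ring is {\em absolutely integrally closed} (a.i.c.) if each nonconstant monic polynomial over it has a root. Quotients and localisations of a.i.c.\ rings are a.i.c., and their local rings are strictly henselian \cite[Tag 0DCK]{Stacks}. We begin by constructing the limit mentioned in the outline.

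\begin{lemma}
\label{tower}
Let $X \subset \P^n_A$ be a closed subscheme, with $A$ a countable noetherian ring. There is a tower of flat covers $X = X_0 \leftarrow X_1 \leftarrow \cdots$ such that every flat cover of every $X_m$ is dominated by some $X_{m'}$. If $X_\infty$ is its limit, then $H^0(X_\infty,\cO)$ is a.i.c., and so are the coordinate rings of the preimages in $X_\infty$ of the standard affine opens of $\P^n_A$.
\end{lemma}
\begin{proof}
A scheme of finite type over $A$ has countably many flat covers up to isomorphism, so a diagonal argument gives the tower. A monic polynomial over $H^0(X_m,\cO)$ defines a flat cover of $X_m$, so it has a root on $X_\infty$. Now let $T^d + \sum f_i T^{d-i}$ be a polynomial over the open subset $x_j \neq 0$ of $X_m$. For $a \gg 0$, each $f_ix_j^{ai}$ extends to a section $F_i$ of $\cO_{X_m}(ai)$. The equation $T^d + \sum F_iT^{d-i} = 0$ in the total space of $\cO_{X_m}(a)$ defines a flat cover of $X_m$, which supplies a root.
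\end{proof}

\subsection{Extending flat covers}
\label{ss:extend}

The goal of this section is the following result.

\begin{proposition}
\label{extend}
Let $X$ be a noetherian scheme with an ample line bundle $\cO(1)$, and let $U \subset X$ be the non-vanishing locus of a section $s$ of a line bundle $\cL$. Assume that $U$ is projective over some noetherian ring. Then, for every flat cover $T \to U$, there are an integer $N$ prime to $p$ and a flat cover $Y \to X$ whose restriction to $U[1/N]$ factors through $T$.
\end{proposition}

We keep this notation throughout \S\ref{ss:extend}, and all vector bundles here have constant rank. The hypothesis on $U$ gives Serre vanishing for $\cO(1)|_U$. We say that a vector bundle on $U$ {\em extends} if it is isomorphic to the restriction of a vector bundle on $X$. Given a vector bundle $W$ on $U$, a finite direct sum of twists $W(a)$ is called {\em $W$-split}. The first lemma is a variant of a trick of Thomason \cite{TT}.

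\begin{lemma}
\label{resolve}
Let $K$ and $W \neq 0$ be vector bundles on $U$. There is an exact sequence of vector bundles
\[ 0 \to K \oplus K' \to E^0 \to \cdots \to E^l \to 0 \]
in which each $E^j$ is $W$-split.
\end{lemma}
\begin{proof}
Since $W \otimes W^\vee \to \cO$ is surjective, any vector bundle is a quotient of some $W(-a)^{\oplus b}$ for each $a \gg 0$. Dually, it is a subbundle of a $W$-split bundle. Choose $l \geq 1$ bounding the coherent cohomological dimension of $U$, and an exact sequence of vector bundles $0 \to K \to D^0 \to \cdots \to D^l \to C \to 0$ with each $D^j$ $W$-split. As $\Ext^{l+1}(C,K) = 0$, we have $D^\bullet \simeq K \oplus C[-l]$ in the derived category. Next choose an exact sequence $0 \to K' \to F^1 \to \cdots \to F^l \to C \to 0$, where the $F^i$ are $W$-split and so negative that $\Ext^{>0}(F^i,D^j) = 0$ for all $i,j$. The composite $F^\bullet \to C[-l] \to D^\bullet$ is then represented by a map of complexes. Its cone has $W$-split terms in degrees $0,\dots,l$, and is quasi-isomorphic to $K \oplus K'$.
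\end{proof}

\begin{lemma}
\label{summand}
Let $\cB$ and $W$ be nonzero vector bundles on $U$ such that $\cB \otimes W$ extends. Then, for every vector bundle $K$ on $U$, there is a vector bundle $K'$ such that $\cB \otimes (K \oplus K')$ extends. In particular, every vector bundle on $U$ is a direct summand of one that extends.
\end{lemma}
\begin{proof}
Put $M = \cB \otimes W$, and denote extensions to $X$ by a bar. We first claim that if $0 \to P_0 \to P_1 \to P_2 \to 0$ is exact and $P_1,P_2$ extend, then $P_0 \oplus M(-a)^{\oplus b}$ extends for some $a,b$. Choose a surjection $\overline{M}(-a)^{\oplus b} \to \overline{P}_2$, with $a$ so large that $\Ext^1_U(M(-a),P_0) = 0$. Over $U$, it lifts to $P_1$. The map $P_1 \to P_2$ extends to a map $\overline{P}_1 \otimes \cL^{-m} \to \overline{P}_2$ for $m \gg 0$. The kernel of the surjection
\[ (\overline{P}_1 \otimes \cL^{-m}) \oplus \overline{M}(-a)^{\oplus b} \to \overline{P}_2 \]
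is a vector bundle on $X$ that restricts to $P_0 \oplus M(-a)^{\oplus b}$. This proves the claim.

Now take $E^\bullet$ as in Lemma \ref{resolve}, and let $Z^j \subset E^j$ be the bundle of cycles. We show by descending induction on $j$ that $\cB \otimes (Z^j \oplus F)$ extends for some $W$-split $F$. This is clear for $j=l$. For the inductive step, tensor $0 \to Z^j \to E^j \oplus F \to Z^{j+1} \oplus F \to 0$ with $\cB$ and apply the claim. The case $j=0$ gives the first assertion. For the second, take $\cB = W = \cO$.
\end{proof}

To apply Lemma \ref{summand} to a given $\cB$, we need to find one suitable $W$. It will come from representation theory. The polynomial $\phi$ below and its Schur positivity are taken from Billey, Rhoades and Tewari \cite{BRT}.

\begin{lemma}
\label{reps}
Let $1 \leq d \leq n$, let $G = \GL_n$, and let $H = \GL_d \times \GL_{n-d} \subset G$. There are nonzero representations $R$ of $G$ and $R'$ of $H$ on finite free $\Z$-modules such that $R|_H \simeq \std_d \otimes R'$ over $\Z_{(p)}$. Here $\std_d$ is the standard representation of $\GL_d$.
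\end{lemma}
\begin{proof}
We first solve the problem for characters. Put
\[ \phi = \prod_{\Sigma \subset \{1,\dots,n\},\ |\Sigma| = d}\ \sum_{j \in \Sigma} x_j, \qquad \phi' = \phi/(x_1 + \cdots + x_d). \]
Let $\cQ$, $\cQ_1$, $\cQ_2$ be the universal quotient bundles of ranks $n$, $d$, $n-d$ on large complex Grassmannians. In terms of Chern roots, $\phi$ is the top Chern class of $\wedge^d \cQ$, and $\phi'$ is the top Chern class of $\bigoplus_{i<d} \wedge^i \cQ_1 \boxtimes \wedge^{d-i} \cQ_2$. These bundles are globally generated, so their top Chern classes are non-negative integral combinations of Schubert classes. The Schubert classes are the Schur polynomials, respectively the products of two Schur polynomials. Hence $\phi$ and $\phi'$ are characters of representations of $G_\Q$ and $H_\Q$. Choose lattices $R_1$ and $R'_1$ in them. Then $R_1|_H$ and $\std_d \otimes R'_1$ have the same character.

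We now use the following facts about tilting modules over $\F_p$ \cite[II.4 and II.E]{Jantzen}. They are determined by their characters, and $\Ext^1$ vanishes between any two of them. They are stable under summands, tensor products and restriction to Levi subgroups. For $q = p^e$, the indecomposable tilting module $T(\mu)$ is projective over the $e$-th Frobenius kernel if and only if $\langle \mu,\alpha^\vee\rangle \geq q-1$ for all simple roots $\alpha$ \cite[II.E.8]{Jantzen}.

Let $\St_q$ be the Weyl module of $G$ over $\Z$ with highest weight $(q-1)(n-1,\dots,1,0)$, and let $\St_q^H$ be the analogous module for $H$. Modulo $p$ these are Steinberg modules, so they are simple, tilting, and projective over the $e$-th Frobenius kernel. By the facts above, each indecomposable summand of $\St_q|_H \otimes \F_p$ is a summand of $\St^H_q \otimes T$ for some tilting $H_{\F_p}$-module $T$. Let $L$ be any finite-dimensional $H_{\F_p}$-module. For $q \gg 0$, the highest weight of $\St_q^H$ stays dominant after adding any weight of $L$ or $L^\vee$, so $L \otimes \St_q^H$ is tilting by Kempf vanishing. Therefore $L \otimes \St_q|_H$ is tilting for $q \gg 0$.

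Put $R = R_1 \otimes \St_q$ and $R' = R_1' \otimes \St_q|_H$ with $q \gg 0$. Modulo $p$, the modules $R|_H$ and $\std_d \otimes R'$ are tilting with the same character, so they are isomorphic. The obstruction to lifting an isomorphism lies in $\Ext^1_{H}(R,\std_d \otimes R') \otimes \Z_{(p)}$. This $\Z_{(p)}$-module is finitely generated \cite[II.B]{Jantzen}, and its reduction modulo $p$ injects into the corresponding group over $\F_p$, which is zero. So it vanishes, and the isomorphism lifts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extend}]
Replacing $T$ by a disjoint union of copies of itself over each connected component of $U$, we may assume that $T = \Spec(\cB)$ with $\cB$ of constant rank $d$. By Lemma \ref{summand}, there is a vector bundle $\cV$ on $X$, say of rank $n$, with $\cV|_U \simeq \cB \oplus Q$. The isomorphism of Lemma \ref{reps} is defined over $\Z[1/N]$ for some $N$ prime to $p$. Replace $s$ by $Ns$, and hence $U$ by $U[1/N]$. Passing to associated bundles gives $R(\cV)|_U \simeq \cB \otimes W$, where $W = R'(\cB,Q)$.

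By Lemma \ref{summand}, some $\cB \otimes (\cO \oplus K')$ extends to a bundle $E_1$ on $X$. After twisting $E_1$ by a power of $\cL$, the section $(1,0)$ extends to a section $e_1$ of $E_1$. Choose a nowhere vanishing section $e_2$ of $E_2 = R(\cV)(a)^{\oplus b}$, for suitable $a$ and $b$. Then $e = (e_1,e_2)$ is a nowhere vanishing section of $E = E_1 \oplus E_2$. We have $E|_U = \cB \oplus \cN$ for a $\cB$-module $\cN$, and $e|_U = (1,\nu)$. Applying the automorphism $(x,y) \mapsto (x,y-x\nu)$, we may assume that $\nu = 0$. Declaring $\cN$ to have square zero makes $E|_U$ a $\cB$-algebra with unit $e$.

Extend its multiplication to a map $\mu:\Sym^2 E \to E \otimes \cL^m$. After multiplying $\mu$ by a power of $s$ and increasing $m$ accordingly, associativity and the identity $\mu(e,x) = s^m x$ hold on all of $X$. Thus $D = E \otimes \cL^{-m}$ is a commutative non-unital $\cO_X$-algebra. In the unital algebra $\cO_X \oplus D$, the image of
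\[ (s^m,-e):\cL^{-m} \to \cO_X \oplus D \]
is killed by $D$, so it is an ideal. It is also a subbundle, because $e$ vanishes nowhere. The quotient is therefore a locally free $\cO_X$-algebra of positive rank, and it restricts to the $\cB$-algebra $E|_U$. Let $Y$ be its spectrum.
\end{proof}

\subsection{The case of \'etale cohomology}
\label{ss:etale}

Once covers can be extended, Theorem \ref{etale} reduces to the affine case.

\begin{proof}[Proof of Theorem \ref{etale}]
Let $A$ be the base ring. The map $(\P^1)^n \to \Sym^n(\P^1) = \P^n$ is a flat cover, so we may assume that $X$ is finite over $(\P^1_A)^n$. We argue by induction on $n$, for all $A$ and $i$ at once.

If $n=0$, then $X$ is affine. Every ring has an a.i.c.\ extension that is a filtered colimit of finite free extensions, and the higher \'etale cohomology of an a.i.c.\ ring with coefficients in $M$ vanishes \cite[Tags 0DCK, 0GY6]{Stacks}. This settles the case $n=0$.

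Let $n>0$ and $\alpha \in H^i_\et(X,M)$. If $i=1$, the torsor defined by $\alpha$ kills it, so assume that $i \geq 2$. Let $t$ be the coordinate on the first factor $\P^1$. Let $U^+$, $U^-$ and $U^0 = U^+ \cap U^-$ be the parts of $X$ lying over $A[t]$, $A[t^{-1}]$ and $A[t^{\pm 1}]$. Each is finite over $(\P^1)^{n-1}$ over the corresponding ring, and each is the non-vanishing locus of a section of a line bundle on $X$. By induction and Proposition \ref{extend}, any class of positive degree on one of these three opens is killed by a flat cover of $X$. This remains true when $X$ is replaced by a flat cover. We may thus assume that $\alpha$ vanishes on $U^+$ and $U^-$. Then $\alpha$ is the Mayer--Vietoris boundary of a class in $H^{i-1}_\et(U^0,M)$, and a further flat cover kills that class.
\end{proof}

\subsection{The case of nilpotent classes}
\label{ss:nil}

In this section, $X$ is projective over a noetherian ring, and $I \subset \cO_X$ is an ideal with $I^{c_0} = 0$ for some $c_0 \geq 1$. The main result is:

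\begin{proposition}
\label{nil}
Let $\cE \to \cE'$ be a surjection of vector bundles on $X$, and let $s \in H^0(X,I\cE')$. If $ps$ lifts to a section $e \in H^0(X,I\cE)$, then $s$ lifts to a section of $\cE$ on a flat cover of $X$.
\end{proposition}

We may assume that $V = \ker(\cE \to \cE')$ has constant rank $r \geq 1$. The lifts of $s$ form a $V$-torsor $\Spec(\cA) \to X$, where $\cA$ is a quotient of $\Sym(\cE^\vee)$. We must find an $\cA$-algebra that is locally free of finite positive rank over $\cO_X$.

Let $J \subset \cA$ be the ideal generated by $\cE^\vee$, and let $y$ be the universal lift of $s$. Fix a finite cover of $X$ by affine {\em charts}, each equipped with a basis of $V$ and a lift $\sigma \in I\cE$ of $s$. On a chart we have $\cA = \cO[t_1,\dots,t_r]$, where $t = y - \sigma$. The ideals $J$ and $\ft = (t_1,\dots,t_r)$ agree modulo $I$, so
\begin{equation}
\label{compare}
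J^{k+c_0} \subset \ft^k \quad\text{and}\quad \ft^{k+c_0} \subset J^k \qquad \text{for all } k \geq 0.
\end{equation}
Call an $\cA$-module {\em admissible} if it is finite locally free over $\cO_X$ and killed by a power of $J$. We first construct enough admissible modules; this is the only place where $e$ is used. The module $M$ in the proof is one of those introduced by Eisenbud, Fl{\o}ystad and Weyman \cite{EFW}.

\begin{lemma}
\label{modules}
For each $m$, the module $\cA/J^m$ is a quotient of an admissible module.
\end{lemma}
\begin{proof}
{\em Step 1: a module in characteristic $0$.} Choose a power $q>1$ of $p$ such that $q/(c_0!\,p^{c_0}) \in \Z_{(p)}$. Let $\GL_r$ act on $\Z[z_1,\dots,z_r]$, the variables spanning the standard representation. Let $\St$ be the Weyl module over $\Z$ with highest weight $\lambda = (q-1)(r-1,\dots,1,0)$, and let $v$ generate its highest weight space. Write $S_\mu$ for the irreducible representation over $\Q$ with highest weight $\mu$. By Pieri's rule,
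\[ \St \otimes \Q[z] = \bigoplus_a S_{\lambda + a}, \qquad a_1 \geq 0, \quad 0 \leq a_2,\dots,a_r \leq q-1. \]
Let $S'$ be the summand with $a = (q,0,\dots,0)$; it contains $v \otimes z_1^q$. Let $M$ be the quotient of $\St \otimes \Q[z]$ by the $\Q[z]$-submodule generated by $S'$. By Pieri's rule again, that submodule only involves summands with $a_1 \geq q$. Weyl's character formula shows that the summands with $a_1 < q$ have total character $\mathrm{ch}(\St) \cdot \prod_i (1 + x_i + \cdots + x_i^{q-1})$. Hence
\begin{equation}
\label{lower}
\dim M \geq \delta := q^r \rk(\St).
\end{equation}

{\em Step 2: an integral form.} Put $\Lambda = \Z[\epsilon_1,\dots,\epsilon_r]/(\epsilon)^{c_0}$. Let $t_i$ act on $M \otimes_\Z \Lambda$ as $z_i - \epsilon_i/p$, and let $\fM \subset M \otimes \Lambda$ be the $\Lambda[t]$-submodule generated by $\St$. It is $\GL_r$-equivariant, it is graded with $t$ and $\epsilon$ in degree $1$, and $\fM \otimes \Q = M \otimes \Lambda$. We claim that $\fM$ is locally free of rank $\delta$ over $\Lambda$.

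Let $L$ be the set of $\Phi \in S' \cap (\St \otimes \Z[z])$ whose first partial derivatives are all divisible by $q$. This is a $\GL_r$-submodule containing $v \otimes z_1^q$. For $\Phi \in L$, we have the relation
\[ 0 = \Phi(t + \epsilon/p) = \Phi(t) + \sum_{0<|a|<c_0} \frac{(\partial^a \Phi)(t)}{a!\,p^{|a|}}\,\epsilon^a \]
in $M \otimes \Lambda$. Its coefficients are $p$-integral by the choice of $q$, so $\Phi(t)$ vanishes in $\fM/(p,\epsilon)\fM$. By Steinberg's tensor product theorem \cite[II.3.17]{Jantzen}, the subspace $\St \otimes \bigoplus_i \F_p z_i^q$ of $\St \otimes \F_p[z]$ is a simple $\GL_r$-module. The image of $L$ meets it nontrivially, and therefore contains it. So $\fM/(p,\epsilon)\fM$ is a quotient of $\St \otimes \F_p[t]/(t_1^q,\dots,t_r^q)$. By Nakayama's lemma, applied degree by degree, there is a surjection $\Lambda_{(p)}^{\oplus \delta} \to \fM_{(p)}$. It is rationally an isomorphism by \eqref{lower}, and hence an isomorphism, as $\Lambda$ is torsion-free. In particular, $\dim M = \delta$. Finally, $\fM[1/p] = (\Z[1/p][z]\cdot\St) \otimes \Lambda$ is free of rank $\delta$ over $\Lambda[1/p]$. This proves the claim.

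{\em Step 3: gluing.} On a chart, the section $\epsilon = p\sigma - e$ of $IV$ defines a map $\Lambda \to \cO$, and $\fM \otimes_\Lambda \cO$ is an admissible module over $\cO[t] = \cA$. By equivariance, it does not depend on the basis of $V$. Replacing $\sigma$ by $\sigma + \eta$, with $\eta \in IV$, replaces $(t,\epsilon)$ by $(t - \eta,\epsilon + p\eta)$. Over the universal ring $\Lambda' = \Z[\epsilon,\eta]/(\epsilon,\eta)^{c_0}$, the two resulting base changes of $\fM$ are torsion-free by Step 2, so they embed in $M \otimes \Lambda'$. Their images are
\[ \Lambda'[z - \epsilon/p] \cdot \St \quad\text{and}\quad \Lambda'[z - \epsilon/p - \eta] \cdot \St, \]
which are equal. This gives equivariant gluing isomorphisms. The same argument with two sets of variables $\eta$ proves the cocycle condition. We obtain an admissible module $\cM$ of rank $\delta>0$ on $X$.

{\em Step 4: jets.} Let $\Delta \subset \cA \otimes_\cO \cA$ be the ideal of the diagonal. Regard $\cQ = (\cM \otimes_\cO \cA)/\Delta^j(\cM \otimes_\cO \cA)$ as an $\cA$-module through the second factor. On a chart it is $\cM \otimes \cO[\tau]/(\tau)^j$, where $\tau = 1 \otimes t - t \otimes 1$, so it is finite locally free over $\cO$. Since $\cA \otimes J \subset \Delta + J \otimes \cA$, it is admissible. Since $\Delta \subset J \otimes \cA + \cA \otimes J$, it surjects onto $\cM \otimes_\cO \cA/J^m$ for $j \gg 0$. Then $\cM^\vee \otimes_\cO \cQ$ is admissible and surjects onto $\cA/J^m$.
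\end{proof}

Our algebra will be a square-zero extension of $\cA/J^k$ for large $k$. We reach it by shortening a perfect complex, in the manner of Roberts and Srinivas \cite{RS}. The point to watch is that the error must be bounded independently of $k$.

\begin{definition}
An {\em $(a,c)$-model} of $\cA/J^k$ is a factorisation $\cA \xrightarrow{u} \cP \xrightarrow{v} \cA/J^k$ of the projection, in the derived category of quasi-coherent $\cA$-modules, such that:
\begin{enumerate}
\item $\cP$ is perfect over $\cO_X$, with Tor-amplitude in $[-a,0]$;
\item the cohomology sheaves of the fibre $\cK$ of $v$ are killed by $J^c$.
\end{enumerate}
\end{definition}

Since $\cH^0(v)$ is surjective, the cohomology of $\cK$ lies in degrees $[-a,0]$.

\begin{lemma}
\label{start}
There are $a$ and $c$ such that $\cA/J^k$ has an $(a,c)$-model for every $k$.
\end{lemma}
\begin{proof}
Let $\cS = \Sym(\cE^\vee)$, with augmentation ideal $\fm$, and put $\cP = \cA \otimes^\L_{\cS} \cS/\fm^k$. The $\cS$-module $\cA$ has a Koszul resolution $K$ of length $a = \rk \cE'$. So $\cP$ is represented over $\cO_X$ by the complex of vector bundles $K/\fm^kK$, and $\cH^0(\cP) = \cA/J^k$. By the Artin--Rees lemma, there is a $c$ such that $\fm^kK \cap dK \subset \fm^{k-c}dK$ for all $k \geq c$. As $K$ is exact in negative degrees, a local section $x$ of negative degree with $dx \in \fm^kK$ lies in $\fm^{k-c}K + dK$. Hence $J^c$ kills $\cH^{<0}(\cP)$. For $k<c$ this is obvious.
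\end{proof}

\begin{lemma}
\label{shorten}
Given $a \geq 1$ and $c$, there is a $c'$ with the following property: for every $k$, if $\cA/J^k$ has an $(a,c)$-model, then it has an $(a-1,c')$-model.
\end{lemma}
\begin{proof}
Let $\cP$ be an $(a,c)$-model, and write $(-)^\vee = \R\cH om_{\cO}(-,\cO)$. The constants $c_1$, $c_2$, $c_3$, $m$ and $m'$ below depend neither on $k$ nor on $\cP$.

We first work on a chart. Put $c_1 = c + c_0$, so that $\ft^{c_1}$ kills the cohomology of $\cK$. Each ideal $\ft^j$ has a linear graded free resolution, obtained by base change from $\Z[t]$. The inclusion $\ft^{j+c_1} \subset \ft^j$ thus lifts to a map of resolutions whose matrix entries are forms of degree $c_1$. So it induces zero on $\Ext^*_\cA(-,\cN)$ for any module $\cN$ killed by $\ft^{c_1}$. By \eqref{compare}, the restriction of $u$ to $\ft^{k+c_0}$ factors through $\cK$. Applying the previous remark to the $a+1$ cohomology groups of $\cK$ in turn, we see that $u$ vanishes on $\ft^{k+c_2}$, where $c_2 = c_0 + (a+1)c_1$. Hence $u$ factors through $\cG = \cA/\ft^{k+c_2}$, which is finite free over $\cO$.

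Let $\cC$ be the cone of $\cG \to \cP$. There is an exact triangle $J^k/\ft^{k+c_2} \to \cK \to \cC$. So the cohomology of $\cC$ lies in degrees $[-a,0]$ and is killed by $J^{c+c_2+c_0}$. It follows that, for some $c_3$, each $t_i^{c_3}$ acts as zero on $\cC$ in the derived category, and hence also on $\cC^\vee$. Taking the fibres of these $r$ zero maps one at a time shows that
\[ \R\Hom_\cA\big(\cA/(t_1^{c_3},\dots,t_r^{c_3}),\cC^\vee\big) \to \cC^\vee \]
has a section. Moreover, $\cH^a(\cC^\vee) \to \cH^a(\cP^\vee)$ is surjective, because $\cH^a(\cG^\vee) = 0$. Put $m = rc_3 + c_0$, so that $J^m \subset (t_1^{c_3},\dots,t_r^{c_3})$. We conclude that the map of sheaves
\begin{equation}
\label{surj}
\cE xt^a_\cA(\cA/J^m,\cP^\vee) \to \cH^a(\cP^\vee)
\end{equation}
is surjective on every chart, and so on $X$.

By Lemma \ref{modules}, we can fix a surjection $\cF_0 \to \cA/J^m$ with $\cF_0$ admissible, say killed by $J^{m'}$. The sheaves $\cE xt^i_\cA(\cA/J^m,\cP^\vee)$ are coherent over $\cO_X$ and vanish for $i<0$. By \eqref{surj} and Serre's theorems, for $b \gg 0$ there is an $\cA$-linear map $(\cA/J^m)(-b)^{\oplus l}[-a] \to \cP^\vee$ that is surjective on $\cH^a$. Put $\cF = \cF_0(-b)^{\oplus l}$. Taking $b$ large, we may also assume that $H^a(X,\cF^\vee) = 0$.

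The cone of $\cF[-a] \to \cP^\vee$ has Tor-amplitude in $[0,a]$ and vanishing $\cH^a$, so it has Tor-amplitude in $[0,a-1]$. Its dual $\cP'$ sits in an exact triangle
\[ \cP' \to \cP \to \cF^\vee[a]. \]
The map $u$ lifts to $\cP'$, since $\Hom_\cA(\cA,\cF^\vee[a]) = H^a(X,\cF^\vee) = 0$. The fibre of $\cP' \to \cA/J^k$ is an extension of $\cK$ by $\cF^\vee[a-1]$. So $\cP'$ is an $(a-1,c+m')$-model.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nil}]
By Lemmas \ref{start} and \ref{shorten}, there is a $c$ such that $\cA/J^k$ has a $(0,c)$-model $\cP$ for every $k$. Take $k>c$. Then $\cP$ is an $\cA$-module that is finite locally free over $\cO_X$, and $\cK = \ker(v)$ is killed by $J^k$. We have
\[ \cP = (\cA \oplus \cK)/\{(x,-u(x)) : x \in J^k\}. \]
Regard $\cA \oplus \cK$ as a ring in which $\cK$ has square zero. As $J^k\cK = 0$, the displayed submodule is an ideal. Hence $\cP$ is an $\cA$-algebra. It surjects onto $\cA/J$, and so onto $\cO_X/I$. Thus $\Spec(\cP) \to X$ is a flat cover on which $s$ lifts.
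\end{proof}

From now on, we write $K/p$ for the derived tensor product $K \otimes^\L_\Z \Z/p$.

\begin{corollary}
\label{nilcor}
\begin{enumerate}
\item For $i \geq 1$, every class in $H^i(X,I/p)$ maps to zero in $H^i(Y,\cO_Y/p)$ for some flat cover $Y \to X$.
\item Every class in $H^1(X,I)[p]$ maps to zero in $H^1(Y,\cO_Y)$ for some flat cover $Y \to X$.
\end{enumerate}
\end{corollary}
\begin{proof}
The Koszul complex on high powers of the homogeneous coordinates gives a finite resolution $\cO_X \to K^0 \to K^1 \to \cdots$ by vector bundles with $H^{>0}(X,IK^j) = 0$. Its sheaves of cycles $Z^j \subset K^j$ are subbundles, and $H^0(X,IK^\bullet)$ computes $\R\Gamma(X,I)$. For (2), apply Proposition \ref{nil} to $K^0 \to Z^1$.

For (1), let $C^j = K^j \oplus K^{j+1}$, with differential $D(x,y) = (dx+py,-dy)$. This complex represents $\cO_X/p$. Its sheaf of cycles $\cE'$ in degree $i$ is the kernel of a surjection $K^i \oplus Z^{i+1} \to Z^{i+1}$, so it is a subbundle of $C^i$. Since $i \geq 1$, the map $D:C^{i-1} \to \cE'$ is surjective. Our class is represented by a section $s = (x,y)$ of $I\cE'$, and $ps = D(0,x)$. By Proposition \ref{nil}, $s$ becomes a coboundary on a flat cover.
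\end{proof}

\subsection{From \'etale to coherent cohomology}
\label{ss:perfd}

In the next two statements, all rings are algebras over $\Z[p^{1/p^\infty}]$. For such a ring $R$, put
\[ \Theta(R) = (\widehat{R})_\perfd/p, \]
where $(\widehat{R})_\perfd$ is the perfectoidisation of the $p$-adic completion of $R$. We need the following properties of this functor, due to Bhatt and Scholze \cite[\S 8, especially 8.4, 8.11 and 8.13]{BS}.
\begin{enumerate}
\item[(a)] $\Theta$ takes values in $D^{\geq -1}$, commutes with filtered colimits, and is a sheaf for the arc-topology of \cite{BM}. In particular, it extends to quasi-compact separated schemes, it is insensitive to nilpotents, and it satisfies Mayer--Vietoris for closed covers.
\item[(b)] $\Theta(R) = R/p$ if $R$ is $p$-torsion-free with perfectoid completion, and $\Theta(R) = R_\perf/p$ if $pR = 0$.
\item[(c)] If $P \to P'$ is a map of perfectoid rings and $R$ is a $P$-algebra, then $\Theta(R) \otimes^\L_P P' = \Theta(R \otimes_P P')$.
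\end{enumerate}

\begin{lemma}
\label{aic}
If $R$ is a.i.c., then $\Theta(R) = R_\red/p$.
\end{lemma}
\begin{proof}
We may assume that $R$ is reduced. If $pR = 0$, then $R$ is perfect, and we are done. Suppose that $R$ is $p$-torsion-free, and let $x \in R[1/p]$ satisfy $x^p \in R$. The powers of $x$ have bounded denominators. For $q$ a power of $p$, the binomial coefficient $\binom{q}{j}$ is divisible by $q$ whenever $p \nmid j$. So $(T-x)^q \in R[T]$ for large $q$. This polynomial has a root in $R$, and the root equals $x$ because $R[1/p]$ is reduced. It follows that the Frobenius $R/p^{1/p}R \to R/pR$ is injective. It is also surjective, so $\widehat{R}$ is perfectoid \cite[Lemma 3.10]{BMS}.

In general, the ideals $\mathfrak{a} = R[p^\infty] = R[p]$ and $\mathfrak{b} = \sqrt{pR}$ have zero intersection. The ring $R/\mathfrak{a}$ is reduced and $p$-torsion-free, and $R/\mathfrak{b}$ is perfect. Each element of $\mathfrak{a}$ has a $p$-th root in $\mathfrak{a}$, so $R/(\mathfrak{a}+\mathfrak{b})$ is perfect too. The lemma holds for these three rings, and hence for $R$ by Mayer--Vietoris.
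\end{proof}

The following is an instance of the compatibility of the Bhatt--Lurie Riemann--Hilbert functor with proper pushforward (compare \cite{BCM}). We deduce the form we need from Scholze's primitive comparison theorem.

\begin{proposition}
\label{acyclic}
Let $B$ be integral over a finitely generated $\Z_{(p)}$-algebra. Let $Z$ be the limit of a tower of finitely presented projective $B$-schemes with affine transition maps. Assume that $\R\Gamma_\et(Z_{\bar{s}},\F_p) = \F_p$ for every geometric point $\bar{s}$ of $\Spec(B)$. Then $\Theta(B) \to \Theta(Z)$ is an isomorphism.
\end{proposition}
\begin{proof}
For a $B$-algebra $R$, let $G(R)$ be the cone of $\Theta(R) \to \Theta(Z_R)$. Then $G$ is an arc-sheaf, is uniformly bounded below, and commutes with filtered colimits. Suppose that $G \neq 0$, and let $n$ be minimal such that $H^nG(R) \neq 0$ for some $R$. Then $H^nG$ takes arc-covers to injections. The ring $R$ has an arc-cover by a product of a.i.c.\ valuation rings, and the connected components of such a product are again a.i.c.\ valuation rings \cite[\S 3]{BM}. By quasi-compactness, a nonzero class stays nonzero on some component. So $H^nG(V) \neq 0$ for an a.i.c.\ valuation ring $V$. By the hypothesis on $B$, the ring $V$ is a filtered union of $B$-subalgebras that are a.i.c.\ valuation rings of finite rank. A valuation ring of finite positive rank has an arc-cover by the product of its rank one subquotients. It therefore suffices to show that $G(V) = 0$ when $V$ is a.i.c.\ of rank at most $1$.

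If $p$ is invertible in $V$, there is nothing to prove. If $V = k$ is a field of characteristic $p$, then Artin--Schreier theory gives $\R\Gamma(Z_k,\cO)_\perf = \R\Gamma_\et(Z_k,\F_p) \otimes k = k$, so $G(k) = 0$. In the remaining cases we may assume that $V$ is $p$-adically complete of rank $1$, with maximal ideal $\fm$ and residue field $k$. By (c), we have $G(V) \otimes^\L_V k = G(k) = 0$. Since $\fm$ is flat and $\fm^2 = \fm$, it is enough to show that the cohomology of $G(V)$ is almost zero, i.e., killed by $\fm$.

Suppose that $pV = 0$. Then $G(V) = C/p$, where $C$ is the cone of $V \to \R\Gamma(Z_V,\cO)_\perf$. The Frobenius $F$ acts bijectively on $H^*(C)$, and $H^*(C)$ is $V$-torsion by the case of fields. Let $x \in H^i(C)$. After applying a power of $F$, we may assume that $x$ comes from the cohomology of a projective scheme over a noetherian subring of $V$. Then all the $F^j(x)$ lie in one finitely generated submodule, so they are killed by one nonzero $\varpi \in V$. Hence $\varpi^{1/p^j}x = 0$ for all $j$, and $\fm x = 0$.

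Suppose finally that $V$ has fraction field $K$ of characteristic $0$. Let $Z'$ be a finitely presented projective $V$-scheme, with adic generic fibre $Z'_\eta$. There are natural almost isomorphisms
\[ \Theta(Z') \approx \R\Gamma_\et(Z'_\eta,\cO^+/p) \approx \R\Gamma_\et(Z'_K,\F_p) \otimes V/p. \]
The second is the primitive comparison theorem for proper, possibly singular, rigid spaces \cite[Theorem 3.17]{Scholze}, combined with the comparison of algebraic and analytic \'etale cohomology. For the first, one may compute the middle term in the v-topology and work on an affine open of $Z'$. Both sides satisfy descent for the cover that adjoins all $p$-power roots of a set of algebra generators. The completed terms of its \v{C}ech nerve are semiperfectoid. For such a ring, the perfectoidisation $P$ is the universal perfectoid ring under it, and both sides are almost $P/p$ by the almost acyclicity of $\cO^+$ on affinoid perfectoids. Passing to the limit over our tower shows that $V/p \to \Theta(Z_V)$ is an almost isomorphism, as required.
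\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Write $S = \Spec(A)$, and assume first that $A$ is finitely generated over $\Z_{(p)}$. Take the tower of Lemma \ref{tower}. Put $B_m = H^0(X_m,\cO)$ and $B = \colim B_m$, and choose a map $\Z[p^{1/p^\infty}] \to B$. Then $B$ is integral over $A$, and $X_\infty = \lim X_m \otimes_{B_m} B$.

We check the hypothesis of Proposition \ref{acyclic} for $X_\infty \to \Spec(B)$. The geometric fibres of each $X_m \to \Spec(B_m)$ are non-empty and connected, which settles degree $0$. For $g \in B_m$, the open subscheme $X_m[1/g]$ is projective over $B_m[1/g]$. By Theorem \ref{etale} and Proposition \ref{extend}, each of its \'etale cohomology classes of positive degree with $\F_p$-coefficients is killed by a flat cover of $X_m$. Thus $H^i_\et(X_\infty[1/g],\F_p) = 0$ for all $g \in B$ and $i>0$. The local rings of $B$ are strictly henselian, so proper base change gives the same vanishing for the geometric fibres.

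Proposition \ref{acyclic}, together with Lemmas \ref{tower} and \ref{aic}, now gives
\begin{equation}
\label{reduced}
B_\red/p \simeq \R\Gamma(X_\infty,\cO_\red/p).
\end{equation}
Let $I_m$ be the nilradical of $X_m$; the nilradical of $X_\infty$ is $\colim I_m$. By \eqref{reduced}, any class in $H^i(X_\infty,\cO/p)$ with $i \geq 1$ comes from some $H^i(X_m,I_m/p)$. It therefore vanishes by Corollary \ref{nilcor} (1). Any class in $H^1(X_\infty,\cO)[p]$ is the boundary of some $b \in H^0(X_\infty,\cO/p)$. By \eqref{reduced}, after changing $b$ by an element of $B$, we may assume that $b$ comes from some $H^0(X_m,I_m/p)$. The class then comes from $H^1(X_m,I_m)[p]$, so it vanishes by Corollary \ref{nilcor} (2). We have shown that $p$ acts bijectively on $H^i(X_\infty,\cO)$ for all $i>0$. As $H^{>0}(X,\cO_X)$ is a finite $A$-module, $Y = X_m$ works for $m \gg 0$.

Next let $A$ be finitely generated over $\Z$. The cover just constructed for $X \otimes \Z_{(p)}$ spreads out to a flat cover of $X[1/N]$ for some $N$ prime to $p$. By Proposition \ref{extend}, after enlarging $N$, it is dominated by the restriction of a flat cover $Y \to X$. Both conclusions of the theorem hold for $Y$ after tensoring with $\Z_{(p)}$. They therefore hold for $Y$, since integers prime to $p$ act invertibly on $p$-power torsion groups.

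Finally, let $A$ be any noetherian ring. Choose finitely many generators for $H^{>0}(X,\cO_X)$ and for its $p$-power torsion submodule. The scheme $X$, these classes, and the relations saying that the latter ones are $p$-power torsion all descend to a finitely generated subring of $A$. The base change of a solution over that subring is a solution over $A$.
\end{proof}

The theorem has a derived form, and a form over bases that are not affine.

\begin{corollary}
Let $f:X \to S$ be a proper morphism of noetherian schemes with a relatively ample line bundle.
\begin{enumerate}
\item If $S$ is affine and $n \geq 1$ is any integer, there is a flat cover $Y \to X$ such that the pullback $\tau_{\geq 1}\R\Gamma(X,\cO_X) \to \tau_{\geq 1}\R\Gamma(Y,\cO_Y)$ is divisible by $n$ as a morphism in the derived category of $S$.
\item If $S$ has an ample line bundle, there is a flat cover $\pi:Y \to X$ such that, for all $i>0$, the pullback $\R^if_*\cO_X \to \R^i(f\pi)_*\cO_Y$ kills the $p$-power torsion and has image in $p\,\R^i(f\pi)_*\cO_Y$.
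\end{enumerate}
\end{corollary}
\begin{proof}
For (1), we may assume that $n = p$ is prime. Iterating Theorem \ref{main} gives a tower of flat covers $Y_m$ such that $p$ is invertible on $\colim \tau_{\geq 1}\R\Gamma(Y_m,\cO)$. Maps out of a bounded complex with coherent cohomology commute with this colimit, so some $Y_m$ works. For (2), cover $S$ by finitely many affine non-vanishing loci of sections of line bundles. Apply Theorem \ref{main} over each, extend by Proposition \ref{extend}, and take the fibre product over $X$. As before, the integers $N$ do no harm.
\end{proof}

\section{Proper morphisms}
\label{sec:proper}

We first check that Theorem \ref{main} contains the earlier results, although they are stated for proper morphisms. The passage through the Stein factorisation is taken from \cite[\S 3]{Bpdiv}.

\begin{corollary}[Bhatt, Bhatt--Lurie]
\label{propercor}
Let $X$ be proper over a noetherian ring. Then the conclusions of Theorem \ref{main} hold for some finite surjective morphism $Y \to X$. If $X$ is integral, then $Y$ may be taken integral.
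\end{corollary}
\begin{proof}
By Chow's lemma, there is a projective surjection $X' \to X$ with $X'$ projective over the base. Fix a finite affine open cover of $X$. By Zariski's main theorem, a finite surjection onto an open subscheme of $X'$ extends to a finite surjection onto $X'$. Apply Theorem \ref{main} repeatedly, both over the base and over each member of the affine cover. We get a tower of finite covers $X'_m$ of $X'$, with maps $h_m:X'_m \to X$, such that $p$ acts bijectively on $\colim H^i(X'_m,\cO)$ and on $\colim \R^ih_{m*}\cO$ for all $i>0$. Let $Y_m = \Spec(h_{m*}\cO)$. Then $Y_m$ and $X'_m$ have the same global functions, and $p$ is invertible on the cone of $\colim \R\Gamma(Y_m,\cO) \to \colim \R\Gamma(X'_m,\cO)$. So $p$ acts bijectively on $\colim H^i(Y_m,\cO)$ for $i>0$, and $Y = Y_m$ works for $m \gg 0$. If $X$ is integral, replace $Y$ by a reduced irreducible component that dominates $X$.
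\end{proof}

\begin{remark}
For flat covers, some supply of vector bundles on $X$ is necessary. Suppose that $X_0$ is a proper variety of dimension at least $2$ over $\overline{\F}_p$ on which every vector bundle is trivial; in particular, $H^1(X_0,\cO) = 0$. Choose a coherent sheaf $\cM$ with $H^2(X_0,\cM) \neq 0$. Replacing $\cM$ by the universal extension of $H^1(X_0,\cM) \otimes \cO$ by $\cM$, we may assume that $H^1(X_0,\cM) = 0$. Then every vector bundle on the square-zero thickening $X = \Spec(\cO \oplus \cM)$ is trivial, and $H^0(X,\cO_X)$ is local. So $\cO_X \to \pi_*\cO_Y$ splits for every flat cover $\pi:Y \to X$, and no flat cover kills $H^2(X,\cO_X) \neq 0$. Thus Theorem \ref{main} could hold for all proper morphisms only if every such variety carried a non-trivial vector bundle.
\end{remark}

\end{document}
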